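# On integers in thin orbits of $\mathrm{SL}_2(\mathbb Z)$, and partial quotients at most three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a subgroup of $\mathrm{SL}(2,\mathbb Z)$, or a subsemigroup of nonnegative matrices, with critical exponent greater than $0.7056$. We show that its matrix coefficients take almost all admissible integer values, with a power saving in the exceptional set. In particular, almost every integer, and almost every prime, is the denominator of a reduced fraction with partial quotients in $\{1,2,3\}$. The proof combines a restriction estimate for thin orbits with new bounds for their multiplicative character sums.

## 1. Introduction

Bourgain and Kontorovich [BK1] showed that the entries of a thin free group without parabolics include almost every integer allowed by congruences, provided that its limit set has dimension above $0.99995$. The test case for how thin an orbit may be is Zaremba's problem: which integers are denominators of fractions with partial quotients at most $A$?

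Density one was proved for $A=50$ in [BK2]. Frolenkov–Kan [FK] and Huang [Hu] lowered the required dimension to $5/6$, giving $A=5$, and Magee–Oh–Winter [MOW] supplied a power saving. Kan reached $0.7807\ldots$, giving $A=4$, and then $0.7748\ldots$ [K1, K2]. The case $A=3$ has dimension $0.70566\ldots$, and our goal is to reach it.

### 1.1. Statement of the Main Theorem

Fix primitive vectors $v_0,w_0\in\mathbb Z^2$, and put
$$\mathcal S=\{\langle v_0\gamma,w_0\rangle:\gamma\in\Gamma\},\qquad \delta_\Gamma=\limsup_{T\to\infty}\frac{\log\#\{\gamma\in\Gamma:\|\gamma\|\le T\}}{2\log T}.$$
An integer is *admissible* if it lies in $\mathcal S \pmod q$ for every $q$.

**Theorem 1.1.** *There is an absolute $\varepsilon_0>0$ with the following property. Let $\Gamma<\mathrm{SL}(2,\mathbb Z)$ be a subgroup with $\delta_\Gamma>0.7056$. Then $\mathcal S$ contains all but $O(N^{1-\varepsilon_0})$ of the admissible integers $|n|\le N$. The same holds for $1\le n\le N$ if $\Gamma$ is only a semigroup, provided that its elements and $v_0,w_0$ have nonnegative entries.*

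**Corollary 1.2.** *All but $O(N^{1-\varepsilon_0})$ positive integers $n\le N$, and hence almost all primes, are denominators of reduced fractions with partial quotients in $\{1,2,3\}$.*

*Proof.* Take the products of even length of $g_a=\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$, $a=1,2,3$. By Hensley [He], $\delta_\Gamma$ is the dimension of the associated Cantor set, which is $0.7056609\ldots$ [Je, FN]. The group generated contains the elementary matrices $g_1^{-1}g_2$ and $g_2g_1^{-1}$, so every integer is admissible. ∎

**Remark 1.3.** Preprints of Shkredov [Sh] and Zhang [Zh] announce Zaremba's conjecture for a large absolute $A$. They do not address small alphabets, and we do not use them.

### 1.2. Methods

We use the circle method. A matrix coefficient of size $N$ is a bilinear form in orbit vectors $x,y$ of sizes $N/Y$ and $Y$. Applying Cauchy–Schwarz and completing the sum over $x$ requires $Y^2>N^{2-2\delta}$ for the diagonal terms, where $\delta$ is the dimension. The other terms involve the moduli $\det(y,y')\approx Y^2$.

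Fractions with these denominators are $1/N$-separated only when $Y^4\le N$, which forces $\delta>3/4$. If the moduli are evenly distributed, the large sieve allows $\delta>1/\sqrt2=0.7071\ldots$. This still misses $A=3$. To pass it, we diagonalize the off-diagonal terms by Dirichlet characters. Few characters have a large eigenvalue, and we show that the exponential sum cannot concentrate on so few.

### 1.3. Local-global?

Density one is expected for all $\delta_\Gamma>1/2$, which would include $A=2$. We do not prove this. Nor do we show that the exceptional set is finite; for semigroups it need not be [RS].

### 1.4. Ingredients

The bilinear framework is that of [BK1, BK2], and Lemma 5.1 is in the manner of [FK]. The restriction estimate, Theorem 5.2, rests on the Furstenberg set theorem of Ren and Wang [RW]. Its proof borrows the pruning of [GMW], and is related to the dimension increment of [BFLM]. The character estimate uses Young's large sieve for rationals [Y], and a divisor argument like the one for affine maps in [GM]. The major arcs use the multiplicity argument of [SX] and Dolgopyat's scheme for transfer operators.

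### 1.5. Organization

Counting estimates are in §2, and the exponential sum is defined in §3. The major arcs are treated in §4, and the minor arcs in §§5–7. The proof is completed in §8.

## 2. Estimates of Orbital Regions

Throughout, $\delta=0.7056$. We use column vectors and $[x,y]=x_1y_2-x_2y_1$, so that $\mathcal S=[v,\Gamma w]$ for some primitive $v,w$. The notation $q\sim Q$ denotes a dyadic range.

### 2.1. Words

**Lemma 2.1.** *There are $c=c(\Gamma)>0$ and arbitrarily large $T$ with the following property. There exist disjoint closed arcs $I^\pm\subset\mathbb P^1(\mathbb R)$ and a set $\mathcal G\subset\Gamma$ of $\lceil T^{2\delta}\rceil$ elements such that, for $g\in\mathcal G$ and either sign:*

1. *$\|g\|\le T/2$, and $|g^{\pm1}x|\ge2cT|x|$ when $x$ has direction in $I^\pm$;*
2. *$g^{\pm1}$ maps the complement of $I^\mp$ into the interior of $I^\pm$;*
3. *the arcs $g^{\pm1}I^\pm$ are pairwise disjoint;*
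4. *$g$ preserves each half-cone over $I^+$.*

*Proof.* Since $\delta_\Gamma>1/2$, $\Gamma$ lies in no virtually cyclic group, so it has no finite orbit on $\mathbb P^1(\mathbb R)$. By compactness, some member of a fixed finite subset of $\Gamma$ moves any given direction a definite distance from any other.

Fix $\delta'\in(\delta,\delta_\Gamma)$ and take $\gg T^{2\delta'}$ elements of norm $\asymp T$. Pigeonhole their expanded and contracted directions $g^\pm$ into short arcs, and multiply on the left by a member of that finite set. Now the $g^\pm$ lie well inside separated arcs $I^\pm$. The singular value decomposition gives (1) and (2), and places $g^{\pm1}I^\pm$ within $O(T^{-2})$ of $g^\pm$.

The longer column of $g^{\pm1}$ is a primitive vector of length $\asymp T$ within angle $O(T^{-2})$ of $g^\pm$, and it determines $g$ up to $O(1)$ choices. So (3) holds for a subset of positive proportion. Keep either the elements preserving the half-cones or those exchanging them, whichever are more numerous. In the second case, pass to products of two and replace $T$ by $T^2$. ∎

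Given a small $\varepsilon>0$, take $T$ so large that constants depending only on $\Gamma$ are below $T^\varepsilon$. Implied constants may depend on $\mathcal G,v,w$. We write $A\lesssim B$ for $A\ll N^{\kappa}B$, where $\kappa\to0$ with $\varepsilon$, and $A\approx B$ for $A\lesssim B\lesssim A$. At the end, $\varepsilon$ is fixed as an absolute constant. Rapidly decaying tails are omitted.

Until §8.2, assume that $v$ and $w$ have directions interior to $I^-$ and $I^+$, respectively. With independent uniform letters $g_i,g_i'\in\mathcal G$, we consider random words $W$ of two kinds, with values $d$:
$$W=g_1\cdots g_\ell,\quad d=[v,Ww];\qquad\qquad W=g_k^{-1}\cdots g_1^{-1}hg_1'\cdots g_k',\quad d=[w,Ww].$$
In the second kind, $h=h_1^{-1}h_2^{-1}h_3h_4$ is fixed, with $h_i\in\mathcal G$ and $h_2\ne h_3$. Thus $h^{\pm1}$ maps $I^+$ into the interior of $I^-$.

A block of $j$ consecutive letters has *size* $T^j$, and $N$ denotes the size of the word. Cutting the word gives $d=[x,y]$ with independent *end vectors* $x,y$, whose sizes multiply to $N$. Lemma 2.1 gives the following facts, with losses $N^{O(\varepsilon)}$.

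**(2.1)** An end vector $x$ of size $X$ is uniform on $\approx X^{2\delta}$ primitive vectors with distinct directions. Also $X\lesssim|x|\ll X$ and $|d|\approx N$.

**(2.2)** If $x=gx'$, with $g$ a block of size $G$, then the direction of $x$ lies in an arc of length $\lesssim G^{-2}$ depending only on $g$. These arcs are $\gtrsim G^{-2}$ apart.

**(2.3)** If $q\lesssim X$, then $\mathbf P(x\equiv a\bmod q)\lesssim q^{-2\delta}$. To see this, condition on all but an innermost block of size a small multiple of $q$.

**(2.4)** Let $g$ be a block of size $G$, and let $|\omega(g)|\le1$. In any permutation representation $\pi$ of $\mathrm{SL}(2,\mathbb Z)$ with amenable stabilizers, $\|\mathbf E\,\omega(g)\pi(g)\|\ll(\log N)^{O(1)}G^{-\delta}$.

Fact (2.4) is Haagerup's inequality [Ha] in a virtually free group, since $g$ has word length $O(\log N)$. It applies to $\ell^2(\mathbb Z^2\setminus0)\cong L^2_0(\mathbb T^2)$.

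### 2.2. Two Large Sieves

Call a block *short* if it has size $G_0\asymp N^{\sqrt\varepsilon}\approx1$. Let $V_q$ be the set of primitive vectors mod $q$, and put $\hat\alpha(\xi)=\sum_x\alpha(x)e([x,\xi])$.

**Lemma 2.2.** *Let $P_1,\dots,P_j$ be weighted averages as in (2.4), over short blocks or their inverses, with $G_0^j\lesssim Q^{3/2}\le N$. Let $\alpha_j=P_j\cdots P_1\alpha_0$, where $\alpha_0$ is the point mass at $v$ or $w$. Then*
$$\Sigma_j:=\sum_{q\sim Q}\sum_{a\in V_q}|\hat\alpha_j(a/q)|^2\lesssim Q^3G_0^{-2\delta j}.$$

*Proof.* Call $a$ *deep* if the lattice $L_a=\{k:[k,a]\equiv0\bmod q\}$ has a nonzero vector shorter than $\sqrt q/(CG_0)$, with $C$ large.

Suppose $a$ is not deep, and $a'/q'$ is within $Q^{-3/2}$ of $a/q$. Then $q'a-qa'\in L_a$ has length $O(\sqrt Q)$, and determines $q'$ mod $q$. So there are $\lesssim1$ such points. By the large sieve and (2.4), the points that are not deep contribute $\lesssim Q^3\|\alpha_j\|_2^2\lesssim Q^3G_0^{-2\delta j}$.

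A lattice of index $q$ has at most two primitive vectors shorter than $\sqrt q$. Lift $\hat\alpha_{j-1}$ to the pairs $(a,k)$ with $k$ such a vector of $L_a$, extending by zero to all other $k\ne0$. On deep points, $\hat\alpha_j$ is obtained by applying $P_j$ to this lift. The pairs have amenable stabilizers, so deep points contribute $\ll(\log N)^{O(1)}G_0^{-2\delta}\Sigma_{j-1}$. Now iterate, noting that $j\ll\varepsilon^{-1/2}$. ∎

Young [Y, Corollary 1.4] proves, for coefficients on coprime nonzero $|x_1|,|x_2|\le V$, that
$$\sum_{s\le D}\ \sideset{}{^*}\sum_{\chi\bmod s}\Big|\sum_x\alpha(x)\chi(x_1)\bar\chi(x_2)\Big|^2\ll(D^2+V^2)^{1+\varepsilon}\|\alpha\|_2^2 .$$
By his Theorem 1.3, it suffices that $|x_1x_2|\le V^2$.

Write $\mathbb P_r=\mathbb P^1(\mathbb Z/r)$. A function on $\mathbb P_r$ is *new* if it is orthogonal to all functions coming from proper divisors of $r$.

**Lemma 2.3.** *Let $\alpha$ be supported on primitive vectors of length $O(D)$, with $D\le N$. Let $\alpha_r^*$ be the new part of its pushforward to $\mathbb P_r$. Then $\sum_{r\le D}|\mathbb P_r|\,\|\alpha^*_r\|_2^2\lesssim D^2\|\alpha\|_2^2$.*

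*Proof.* The four vectors on the axes are harmless. Put
$$\alpha[f_1,f_2,\chi]=\sum_{f_1\mid x_1,\ f_2\mid x_2}\alpha(x)\chi(x_1/f_1)\bar\chi(x_2/f_2).$$
Let $r=l^k$ be a prime power. Consider these functionals with $(f_1,f_2)=1$, $\chi$ primitive mod $s>1$, and $f_1f_2s=r$. They are new and orthogonal, with squared norm $\varphi(s)$. By a dimension count, their complement in the new space is spanned by the new parts of the point masses at $0$ and $\infty$. These two have norm $\asymp1$ and make an angle $\asymp 1$. Each is $1_{l^k\mid x_i}$ minus $O(1/l)$ times $1_{l^{k-1}\mid x_i}$.

Taking tensor products gives, for all $r$,
$$|\mathbb P_r|\,\|\alpha_r^*\|_2^2\lesssim\sum_{f_1f_2f_3s=r}\frac{f_1f_2}{f_3}\sideset{}{^*}\sum_{\chi\bmod s}|\alpha[f_1,f_2,\chi]|^2.$$
For fixed $f_i$, Young's constant for the sum over $s$ is $\lesssim D^2/(f_1f_2)$. The divisor bound finishes the proof. ∎

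### 2.3. Proportional Pairs

The next sum is $\lesssim Q^{-2\delta}$ by (2.3) and the divisor bound. We need a saving over this.

**Theorem 2.4.** *Let $x,x'$ be independent copies of an end vector of size $(QE)^{1/2}$, with all letters in $\mathcal G$ or all in $\mathcal G^{-1}$. If $1\le E\le Q^{0.53}$, then*
$$\sum_{q\sim Q}\sum_{\lambda\bmod q}\mathbf P(x'\ne x,\ x'\equiv\lambda x\bmod q)^2\lesssim Q^{-2\delta}\big(E^{-0.2862}+Q^{-0.5888}E^{0.8552}\big).$$

*Proof.* By symmetry, take $x=\gamma w$ and $x'=\gamma'w$, and change basis so that $w=(1,0)$. The congruence says that $z=\gamma^{-1}\gamma'w\equiv(\lambda,0)$.

A common initial block of size $G$ has probability $\approx G^{-2\delta}$, and replaces $E$ by $E/G^2$. Since $E^{2\delta}$ times the claimed bound increases with $E$, we may assume that $z$ comes from a word of the second kind of size $QE$. The case $E\lesssim1$ follows from (2.3).

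Put $L=E^{1/8}$, $V=(E/L)^{1/\delta}$ and $K=(QE/V)^2$. Write $z=uy$, with $y$ of size $V$, and $\xi_u=u^{-1}w$. If $q\mid z_2$, then $z_2=eq$ with $|e|\lesssim E$; we treat $e>0$, the other sign being the same. Note that $e\mid z_2$ means $y=\xi_u$ in $\mathbb P_e$. Decompose the density of $y$ into new parts:
$$a_e(\xi):=|\mathbb P_e|\,\mathbf P(y=\xi\text{ in }\mathbb P_e)=\sum_{r\mid e}a_r^*(\xi).$$

*Large densities.* For $r\sim D$, write $y=gy_1$ with $y_1$ of size $D$. Let $v_r$ be the mean square of the new part of the density of $y_1$ on $\mathbb P_r$. Put $k_r=1+D^{2\delta-1}v_r$. Lemma 2.3 gives $\sum_{r\sim D}k_r\lesssim D$. By Cauchy–Schwarz,
$$|a_r^*(\xi_u)|^2\le v_r|\mathbb P_r|\,\mathbf P_{g,g'}\big(r\mid[g^{-1}\xi_u,g'^{-1}\xi_u]\big)\lesssim k_r\big(L^2+D^{2-2\delta}\pi_r(u)\big).$$
Here $\pi_r(u)\le1$ is the part of the probability with $g\ne g'$. The divisor bound gives $\sum_r\pi_r(u)\lesssim1$.

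Choose $L_1\approx L$ sufficiently large. Then $|a_r^*(\xi_u)|>L_1k_r$ implies both
$$D^{1-\delta}\gtrsim L\qquad\text{and}\qquad|a_r^*(\xi_u)|\lesssim D^{2-2\delta}\pi_r(u)/L.$$
Call $(u,e)$ *bad* if $a_e(\xi_u)>2L_1\sum_{r\mid e}k_r$. For a bad pair, the divisors just described supply at least half of $a_e(\xi_u)$. Therefore
$$\sum_e\mathbf P\big(e\mid z_2,\ (u,e)\text{ bad}\big)\lesssim\max_{D^{1-\delta}\gtrsim L}\frac{D^{1-2\delta}}L\lesssim L^{-\delta/(1-\delta)}\le E^{-0.29}.$$
By (2.3), bad pairs contribute $\lesssim Q^{-2\delta}E^{-0.29}$.

*The remaining pairs.* Let $h_e(q,\lambda)$ be the probability that $(u,e)$ is not bad, $z_2=eq$, and $z_1\equiv\lambda\bmod q$. Two vectors counted by the same $h_e(q,\lambda)$ have slopes $z_1/z_2$ differing by a multiple of $1/e$. By (2.2), the slope is within $\lesssim1/K$ of a bounded number $\omega_u$, and the $\omega_u$ are $\gtrsim1/K$ apart.

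Since $K\ge E$, the second vector has $\lesssim1$ possibilities given the first vector and its own block $u'$. Hence
$$\|h_e\|_2^2\lesssim(QE)^{-2\delta}\,b_e\,\frac Le\sum_{r\mid e}k_r,\qquad b_e:=K^\delta\,\mathbf P\big(\|e(\omega_u-\omega_{u'})\|\lesssim E/K\big).$$
A Fejér majorant, the divisor bound and the large sieve give
$$\sum_eb_e\lesssim K^{\delta-1}E\sum_e\sum_{|k|\le K/E}\big|\mathbf E\exp(2\pi ike\omega_u)\big|^2\lesssim E^2K^{\delta-1}+E.$$
By Cauchy–Schwarz, $(\sum_e\|h_e\|_2)^2\lesssim(QE)^{-2\delta}L(E+E^2K^{\delta-1})$. Substituting the values of $L$ and $K$ gives the theorem. ∎

## 3. Setup of the Exponential Sum and Major/Minor Arcs

For a word of either kind and of size $N$, put
$$S_N(\theta)=\mathbf E\,e(\theta d).$$
For functions on the circle we use the normalization $\|F\|^2=N\int_0^1|F|^2$.

Suppose the words of the first kind have $d>0$; their sign is constant by Lemma 2.1. Let $U\ge0$ be smooth, supported in $[1/2,4]$, and equal to $1$ on $[1,2]$. Summing over words of the first kind of all lengths $\ell$, define
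$$R_M(n)=U(n/M)\sum_\ell\mathbf P(d=n).$$
Only $O(\log M)$ lengths contribute, and all have $N=T^\ell\approx M$.

Let $Q_0=M^{c_0}$, with $c_0$ a small absolute constant. Fix an even Schwartz function $k$ with $1_{[-1/2,1/2]}\le\hat k\le1_{[-1,1]}$, and put
$$\mathfrak M(\theta)=\sum_{q\le Q_0}\ \sideset{}{^*}\sum_{a\bmod q}\hat k\big(\|\theta-a/q\|M/Q_0\big).$$
Write $R_M=\mathcal M_M+\mathcal E_M$, where $\widehat{\mathcal M}_M=\mathfrak M\hat R_M$.

## 4. The Major Arcs

**Theorem 4.1.** *The closure $H$ of $\langle\mathcal G\rangle$ in $\mathrm{SL}(2,\hat{\mathbb Z})$ is open. If $M$ is large and the integer $n\in[M,2M]$ lies in $[v,Hw]\subset\hat{\mathbb Z}$, then $\mathcal M_M(n)\gg(M\log\log M)^{-1}$.*

It matters that $c_0$ is independent of $\mathcal G$, so we need a gap with an absolute exponent.

### 4.1. A Spectral Gap

**Lemma 4.2.** *Let $\rho$ be an irreducible representation of $\mathrm{SL}(2,\hat{\mathbb Z})$ of exact level $q$, and let $t$ be real. If $A=\max(q,|t|)\ge A_0(\mathcal G)$, then words of the first kind satisfy*
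$$\|\mathbf E\,|d|^{it}\rho(W)^{-1}\|\ll A^{C}N^{-c_1},$$
*with $C,c_1>0$ absolute.*

*Proof.* In this proof, $\lesssim$ refers to $A$ in place of $N$. On vector-valued functions of a direction in $I^+$, represented by a unit vector $\xi$, define
$$\mathcal Lf(\xi)=\mathbf E_{g\in\mathcal G}|g\xi|^{it}\rho(g)^{-1}f(g\xi).$$
Contraction gives $\mathrm{Lip}(\mathcal L^jf)\le BA\sup|f|+T^{-j}\mathrm{Lip}f$, with $B=B(\mathcal G)$. Use the norm $\sup|f|+\mathrm{Lip}f/(BA)$. It suffices to prove $\sup|\mathcal L^jf|\le A^{-1/10}$ for $f$ of norm one and $T^j\asymp A^{20}$. Indeed, $\mathcal L^{2j}$ then has norm at most $A^{-1/20}$, and we iterate, starting from $|[v,\xi]|^{it}$ times a constant vector.

Condition on the outermost block $u$ of size $A^2$. The value of $f$ is then constant up to $O(1/A)$.

Suppose first that $A=q$. Let $F\ge0$ be a function on $\mathrm{SL}(2,\mathbb Z/q)$, with norms taken in the uniform probability measure. Majorize the sum over $\mathcal G$ by the sum over the whole ball of radius $T$, and thicken this to a ball in $\mathrm{SL}(2,\mathbb R)$. The bound $\lambda_1\ge\frac14-(\frac7{64})^2$ for congruence groups [KS] gives, with an absolute constant,
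$$\|\mathbf E_{g\in\mathcal G}\,gF\|_2\ll T^{-2\delta}\big(T^2\|F\|_1+T^{1.22}\|F\|_2\big).$$
The coefficient of $\|F\|_2$ is below $T^{-1/6}$. So a block of size at least $q^9$ has a density mod $q$ with bounded $L^2$ norm. Since $\dim\rho\gg q^{1/2}$ (see [BG]), Plancherel bounds its average in $\rho$, with any bounded weights, by $O(q^{-1/4})$.

Now suppose that $A=|t|$. Write the block as $ug_1g_2g_3$, with $g_1,g_2$ of size $\sqrt A$, and condition on $g_3$. Then
$$|ug_1g_2g_3\xi|=\|ug_1\|\,|g_2g_3\xi|\,|\sin(\omega_1-\omega_2)|\,(1+O(A^{-2})).$$
Here $\omega_1$ is the contracted direction of $ug_1$, and $\omega_2$ is the direction of $g_2g_3\xi$. They lie in disjoint arcs, and each runs over $\approx A^\delta$ points that are $\gtrsim1/A$ apart. The mixed derivative of $\log|\sin(\omega_1-\omega_2)|$ does not vanish. By $TT^*$ and nonstationary phase, the matrix $|\sin(\omega_1-\omega_2)|^{it}$ has norm $\lesssim A^{1/2}$. So the average is $\lesssim A^{1/2-\delta}$. ∎

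### 4.2. Conclusion

No irreducible representation of level at least $A_0$ has an $H$-fixed vector. Hence $H$ contains the principal congruence subgroup of level $q_0=\lceil A_0\rceil!$. With $c_q$ the Ramanujan sum,
$$\mathcal M_M(n)=\sum_{q\le Q_0}\sum_\ell\mathbf E\,c_q(d-n)K_n(d),\qquad K_n(x)=U\Big(\frac xM\Big)\frac{Q_0}Mk\Big(\frac{(x-n)Q_0}M\Big).$$
Expand $c_q([v,Ww]-n)$ in matrix coefficients, and $K_n$ in the characters $x^{it}$. By Lemma 4.2, we may drop the representations whose level does not divide $q_0$, and insert $\hat k(t/2A_0)$. The error is $O(Q_0^{O(1)}M^{-1-c_1/2})$, which is acceptable for small $c_0$. What remains is
$$\sum_{h\in H\bmod q_0}\mathfrak S_h(n)\int K_n(e^s)D_h(s)\,ds,\qquad D_h(s)=\sum_\ell\mathbf E\,1_{W\equiv h}\,k_1(s-\log d).$$
Here $k_1$ is a fixed Schwartz function of integral one, and $\mathfrak S_h(n)$ is the mean of $\sum_{q\le Q_0}c_q([v,\gamma w]-n)$ over $\gamma\equiv h \bmod q_0$.

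Apply the renewal theorem [La] to the shift extended by $W\bmod q_0$, or to a power of it if it is periodic. It says that $D_h(s)$ tends to a positive limit. Its nonlattice hypothesis holds, since otherwise $\mathcal L$ would have spectral radius one for some $\rho$ and arbitrarily large $t$. So each integral is positive and $\asymp1/M$.

Modulo a prime $l\nmid q_0$, the vector $\gamma w$ is uniform among nonzero vectors, and higher powers of $l$ contribute nothing. Thus
$$\mathfrak S_h(n)=q_0\,1_{[v,hw]\equiv n\,(q_0)}\prod_{l\nmid q_0}\Big(1-\frac{c_l(n)}{l^2-1}\Big)+O(M^\varepsilon/Q_0).$$
The product is $\gg1/\log\log M$. This proves Theorem 4.1. ∎

## 5. Minor Arcs I: Large Values of $S_N(\theta)$

### 5.1. A Pointwise Bound

**Lemma 5.1.** *Let $\theta=a/q+\beta$, with $(a,q)=1$, $q\le\sqrt N$ and $|\beta|\le1/(q\sqrt N)$. Put $K=1+N|\beta|$. Then $|S_N(\theta)|^2\lesssim(qK)^{2-3\delta}$.*

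*Proof.* Cut the word with $x$ of size $X=CqK$, where $C$ is large. Cauchy–Schwarz and the large sieve give
$$|S_N(\theta)|^2\lesssim X^{2-2\delta}\max_y\mathbf P_{y'}\big(\|\theta(y-y')\|\le1/X\big).$$
The event forces $y'\equiv y\bmod q$ and $|y-y'|\ll N/(XK)$. By (2.2), the outer block of $y'$ of size $\sqrt K$ has $\lesssim1$ possibilities. The remainder has size $\gg q$, so (2.3) applies to it. The probability is therefore $\lesssim K^{-\delta}q^{-2\delta}$. ∎

### 5.2. A Restriction Estimate

Let $g$ be a block of size $G$ in an end vector $gx'$. Let $I$ be the arc $I^\pm$ containing the direction of $x'$. A function $\psi$ on $\mathbb T^2$ has *size $X$* if it is a combination of characters $e([x,\xi])$ with $|x|\approx X$ and with directions in a fixed compact subset of the interior of $I$.

Such a function is reproduced by a smooth Fourier multiplier $\Pi$ whose range consists of functions of size $X$. The kernel of $\Pi$ has $L^1$ norm $\lesssim1$ and is negligible beyond distance $\approx1/X$. In particular, sums of powers of local suprema of $|\psi|$ over $1/X$-separated points are $\lesssim X^2$ times the corresponding integrals.

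Put $P\psi(\xi)=\mathbf E\,\psi(g^{-1}\xi)$, which has size $GX$. By (2.2), its summands have spectra $\gtrsim X/G$ apart. Hence
$$\|P\psi\|_2^2\approx G^{-2\delta}\|\psi\|_2^2.\tag{5.1}$$

**Theorem 5.2.** *For $p=2/\delta$, we have $\|P\psi\|_p^p\lesssim G^{-2}\|\psi\|_p^p$.*

At resolution $1/J$, a *$(t,C)$-set* is a set with at most a fraction $C\rho^t$ of its elements in any ball of radius $\rho\ge1/J$. We use the following result [RW, Theorem 4.1].

> Given $s\in(0,1]$, $t\in(0,2]$ and $\eta>0$, there is $\eta'>0$ such that the following holds for large $J$. Take a $(t,J^{3\eta'})$-set of $1/J$-squares in $[0,1]^2$. Through each square, take $\asymp k$ dyadic $1/J$-tubes whose slopes form an $(s,J^{3\eta'})$-set. Then there are $\gg kJ^{\min(t,(s+t)/2,1)-\eta}$ tubes in all.

We take $s=\delta/2$. By rounding $t$ down, we may choose $\eta'$ independently of $t\in[0,2]$.

*Proof.* The estimate holds trivially with an extra factor $G^2$. Suppose that it holds for all blocks with an extra factor $G^\omega$, where $0<\omega\le2$. We shall replace $\omega$ by $(1-c)\omega$, where $c>0$ is bounded below as long as $\omega$ is. Iteration then proves the theorem. We may assume that $G$ is at least a fixed power of $N$. Let $\eta$ be a small multiple of $\omega$, let $\|\psi\|_p=1$, and let $X$ now denote the size of $P\psi$.

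*Step 1: choice of scale.* Choose $\lambda$ and a $1/X$-separated set $\Omega$ such that $|P\psi|\ge\lambda$ on $\Omega$ and
$$\|P\psi\|_p^p\lesssim\Lambda:=\lambda^p|\Omega|X^{-2}.$$
Let $\zeta(j)$ be the largest number of points of $\Omega$ in a square of side $j/X$. After pigeonholing at the scales $j=N^{i\varepsilon}$, every dyadic square of side $j/X$ meeting $\Omega$ contains $\approx\zeta(j)$ points.

Choose $J\in[2,G^{\omega/4}]$ to maximize $\log\zeta(j)/\log j+\eta'\log\log j$. The first term is bounded, so $J\ge G^{c'}$ for some $c'=c'(\omega)>0$. Writing $\zeta(J)=J^t$, we have $\zeta(j)\le J^{\eta'}j^t$ for $2\le j\le J$.

Thus, after rescaling, $\Omega$ is a $(t,J^{3\eta'})$-set in each square of side $J/X$ that it meets. This persists for subsets of size $\approx|\Omega|$, once squares that have lost too many points are discarded. If $B$ is the total area of the squares, then $\Lambda\approx\lambda^pBJ^{t-2}$.

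Write $P\psi=P'\psi'$, where $P'$ is the outer block of size $\sqrt J$. By hypothesis, $\|\psi'\|_p^p\lesssim(G/\sqrt J)^{\omega-2}$. For some dyadic $a$, the function $\psi_a=\Pi(\psi'1_{|\psi'|\sim a})$ satisfies $|P'\psi_a|\gtrsim\lambda$ on a subset of $\Omega$ of size $\approx|\Omega|$. Replace $\Omega$ by this subset.

We have $\lambda\lesssim a$ and $|\psi_a|\lesssim a$. Moreover, $\psi_a$ is negligible outside a neighborhood $\Omega'$ of $\{|\psi'|\sim a\}$ of radius $\approx\sqrt J/X$. The area $\rho$ of $\Omega'$ satisfies
$$a^p\rho\lesssim\|\psi'\|_p^p,\qquad a^2\rho\lesssim\|\psi'\|_2^2.$$
If $\rho\ge J^{-\delta}$, then (5.1) gives $\Lambda\lesssim a^p\lesssim J^2G^{-2}\le G^{\omega/2-2}$, and we are done. So assume $\rho<J^{-\delta}$.

*Step 2: pruning.* Factor $P'=P_1\cdots P_r$ into $r=\lceil1/\eta'\rceil$ equal blocks, and put $j_i=J^{i/r}$. Starting from $\psi_r=\psi_a$, define
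$$\psi_i^\flat=\psi_i1_{|\psi_i|\le\lambda j_i^s},\qquad\psi_{i-1}=P_i\Pi\psi_i^\flat.$$
Then
$$P'\psi_a=\psi_0+\sum_{i=1}^rP_1\cdots P_i\Pi(\psi_i-\psi_i^\flat).$$
The hypothesis, applied to each block, gives $\|\psi_i\|_p^p\lesssim(G/\sqrt{j_i})^{\omega-2}$. Note that $s(p-2)=1-\delta$. By (5.1), the $i$th summand has squared $L^2$ norm
$$\lesssim j_i^{-\delta}(\lambda j_i^s)^{2-p}\|\psi_i\|_p^p\lesssim\lambda^{2-p}G^{\omega-2}j_i^{-\omega/2}.$$
If some summand is $\gtrsim\lambda$ at $\approx|\Omega|$ points, then $\Lambda\lesssim G^{\omega-2}j_1^{-\omega/2}$, and we are done. Otherwise we may assume that $|\psi_0|\gtrsim\lambda$ on $\Omega$.

*Step 3: tubes.* Fix $\xi\in\Omega$. Let $m(g_1\cdots g_i)$ be the supremum of $|\psi_i^\flat|$ on a ball about $(g_1\cdots g_i)^{-1}\xi$ of radius $\approx\sqrt{j_i}/X$, with the implied factor increasing with $i$. Then
$$\lambda\lesssim\mathbf E\,m(g_1),\qquad m(g_1\cdots g_i)\lesssim\mathbf E_{g_{i+1}}m(g_1\cdots g_{i+1}).$$
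Choose $g_1,\dots,g_r$ successively, with probabilities proportional to $m$. By telescoping, $g_1\cdots g_i$ has probability
$$\lesssim j_i^{-\delta}m(g_1\cdots g_i)/\lambda\le j_i^{-s}.$$
A full product $g$ has probability $\lesssim J^{-\delta}a/\lambda$, and we may ignore those with $g^{-1}\xi\notin\Omega'$, after enlarging $\Omega'$ slightly.

Pigeonholing these probabilities gives $k=\pi J^\delta$ products, with $\lambda/a\lesssim\pi\lesssim1$. By (2.2), their directions form an $(s,J^{3\eta'})$-set. Refining $\Omega$, we may take $k$ independent of $\xi$.

For each such $g$, the set $g\Omega'$ contains a tube through $\xi$, in the direction of $g$, with dimensions $\approx X^{-1}\times JX^{-1}$. By the Ren–Wang theorem, the mean of $P'1_{\Omega'}$ on each slightly enlarged square is therefore $\gtrsim J^{-\eta}\tau$, where
$$\tau=\pi J^{\min(t,(s+t)/2,1)-1}.$$
For the rest of the proof, suppress factors $J^{O(\eta)}$. Taking the integral of $P'1_{\Omega'}$, and its $L^2$ norm using (2.4), gives
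$$B\tau\lesssim\rho,\qquad B\tau^2\lesssim\rho J^{-\delta}+\rho^2\lesssim\rho J^{-\delta}.$$

*Step 4: three ranges.* We claim that $\Lambda\lesssim a^p\rho/J$.

- If $t\le s$, then $\Lambda\lesssim a^p\pi BJ^{t-2}=a^pB\tau/J$.
- If $s\le t\le2-s$, then $\Lambda\lesssim a^p\pi^2BJ^{t-2}=a^pB\tau^2J^{-s}\lesssim a^p\rho J^{-3\delta/2}$. This suffices, as $\delta>2/3$.
- If $t\ge2-s$, then $\tau=\pi$. The summands of $P'\psi_a$ are locally orthogonal on each square, so $\lambda^2J^t\lesssim a^2J^{2-\delta}$. Hence
$$\Lambda\lesssim a^pB\pi^2(\lambda/a)^{p-2}J^{t-2}\lesssim a^p\rho J^{-1-(2-t)(2\delta-1)/\delta}.$$

Thus $\Lambda\lesssim G^{\omega-2}J^{-\omega/2+O(\eta)}$, which is the required gain. ∎

### 5.3. Counting Large Values

Let $\mathfrak B(N)\ge1$ be the maximum of $N'\int|S_{N'}|^2$ over words of the second kind of size $N'\le N$, and put $\mathfrak B=\mathfrak B(N^{0.6})$. We show in §8 that $\mathfrak B\lesssim1$.

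Let $y,y'$ be independent right end vectors of size $Y\ll N^{0.295}$. After removing their common initial block, $[y,y']$ is the value of a word of the second kind. Summing over the size of this block, and using $\delta>1/2$, gives
$$\sum_{n\ne0}\mathbf P([y,y']=n)^2\lesssim\mathfrak B/Y^2.\tag{5.2}$$

For weights $b(n)\ge0$ on $0<|n|\le N$, and $1/N\le\rho\le1$, we have
$$\sum_nb(n)1_{\|n\theta\|\le\rho}\ll\rho\|b\|_1+r(\theta),\qquad\int r^2\lesssim\rho\|b\|_2^2.\tag{5.3}$$
Indeed, insert a Fejér majorant, and apply Parseval and the divisor bound to its nonzero frequencies.

Take $Y^2=\Delta_0:=N^{1/(1+\delta)}$, so that $\Delta_0/N=\Delta_0^{-\delta}$. Including the diagonal $y=y'$, we obtain
$$D(\theta):=\mathbf P\big(\|\theta[y,y']\|\lesssim\Delta_0/N\big)\lesssim\Delta_0^{-\delta}+r_0(\theta),\qquad\int r_0^2\lesssim\mathfrak B/N.\tag{5.4}$$

**Theorem 5.3.** *Suppose that $\sup_{|\beta|\le1/N}|S_N(\theta+\beta)|\ge\lambda$ on a set $\mathcal Z$ of measure $Z/N$. Then*
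$$\lambda^pZ\lesssim\Delta_0^{-\delta}+(\mathfrak B/Z)^{1/2}.$$

*Proof.* Put $X=N/Y$ and $\psi(\xi)=\mathbf E\,e([x,\xi])$. Then $S_N(\theta)=\mathbf E\,\psi(\theta y)$, and $X^2\|\psi\|_p^p\lesssim1$ by Theorem 5.2.

Choose $\theta$ uniformly in $\mathcal Z$, and let $m$ be the distribution of $\theta y$ among squares of side $1/X$. Hölder's inequality gives $\lambda\lesssim\|m\|_{p'}\le\|m\|_2^{2/p}$.

If $\|\theta y-\theta'y'\|\lesssim1/X$, then pairing with $y'$ gives $\|\theta[y,y']\|\lesssim Y/X$. Also, $y'$ is primitive and much shorter than $X$, so $\theta'$ is confined to an interval of length $\lesssim1/N$. Therefore $\|m\|_2^2\lesssim Z^{-1}\mathbf E_\theta D(\theta)$. Now apply (5.4) and Cauchy–Schwarz. ∎

**Corollary 5.4.** *If $\mathcal Z$ has measure $\ll N^{-0.16}$, and $|S_N|\le\lambda$ on $\mathcal Z$, then*
$$\|S_N1_{\mathcal Z}\|^2\lesssim N^{-0.04}+\mathfrak B^{1/3}\lambda^{0.11}.$$
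*Any $1/N$-separated set on which $|S_N|\ge N^{-0.1}$ has $\lesssim\mathfrak B^{1/3}N^{0.189}$ points.*

*Proof.* On a dyadic level set $|S_N|\sim\lambda'$ in $\mathcal Z$, Theorem 5.3 gives
$$\lambda'^2Z\lesssim Z^{1-\delta}\Delta_0^{-\delta^2}\ll N^{-0.04}\qquad\text{or}\qquad Z\lesssim\mathfrak B^{1/3}\lambda'^{-4/(3\delta)}.$$
Since $4/(3\delta)<1.89$, the first claim follows. For the second, apply the theorem to the $1/N$-neighborhood of the set. ∎

## 6. Minor Arcs II: Average over Characters

For a function $F$ on the circle and any character $\chi$ mod $q$, put
$$F_\beta(q,\chi)=\varphi(q)^{-1/2}\sideset{}{^*}\sum_{a\bmod q}F(a/q+\beta)\bar\chi(a).$$
Let $N^{0.5848}\le Q\ll N^{0.59}$. Call $q\sim Q$ *flat* if the left and right end vectors of size $Q^{1/(2\delta)}$ each satisfy $\mathbf P(q\mid[x,x'])\le N^{0.0104}/Q$. By (2.1) and the divisor bound, all but $\lesssim QN^{-0.0104}$ moduli are flat. Put
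$$c_-=N^{0.5848}Q^{-2},\qquad c_+=N^{0.0052}Q^{-1}.$$

**Theorem 6.1.** *Let $c(q,\chi)$ be supported on flat moduli, with its nonzero values satisfying $c_-\le c\ll c_+$. Suppose that $\sum c^2\lesssim Q^{1-2\delta}$ and $\sum c^3\lesssim\mathfrak BQ^{-2\delta}$. Then, for $S=S_N$ and $|\beta|\le N^{-1+O(\varepsilon)}$,*
$$\sum_{q,\chi}c(q,\chi)|S_\beta(q,\chi)|^2\lesssim\mathfrak BN^{-0.4152}.$$

### 6.1. Rewriting $S_N$

Cut the word into $O(\varepsilon^{-1/2})$ short blocks. All sizes below are rounded to whole blocks. The factor $e(\beta d)$ is a smooth function of the entries of these blocks divided by $G_0$, and each derivative costs $N^{O(\varepsilon)}$. After a smooth cutoff, its Fourier transform has $L^1$ norm $N^{O(\sqrt\varepsilon)}$. So we may take $\beta=0$, provided each short block is given an arbitrary unimodular weight.

Let $\Pi_\chi$ be the projection onto the functions on $V_q$ that transform by $\chi$ under scalars. For a weighted distribution $\alpha$ of an end vector, put
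$$\nu(\alpha)=\|\Pi_\chi\hat\alpha(\cdot/q)\|^2_{\ell^2(V_q)},\qquad\nu^+(\alpha)=q^2\|\Pi_{\bar\chi}(\alpha\bmod q)\|_2^2.$$
Parseval gives $\nu\le\nu^+$. If $\alpha,\alpha'$ are the two sides of a cut, then $S(a/q)=\sum_y\alpha'(y)\hat\alpha(ay/q)$. By Cauchy–Schwarz,
$$|S(q,\chi)|^2\le q^{-1}\nu(\alpha)\nu^+(\alpha').\tag{6.1}$$

Expanding the projection gives
$$\nu^+(\alpha)=\frac{q^2}{\varphi(q)}\sum_\lambda\chi(\lambda)\sum_{x'\equiv\lambda x}\alpha(x')\overline{\alpha(x)}.$$
In particular, $\nu^+(\alpha)\lesssim q\,\mathbf P(q\mid[x,x'])$.

Now let the end vector have size $Q^{(1+u)/2}$, with $0\le u\le0.53$. The terms $x=x'$ give $\lesssim Q^\sigma$, where $\sigma=1-\delta-\delta u$. By Theorem 2.4 and Parseval, the remainder $\nu^{\rm off}$ satisfies
$$\sum_{q\sim Q}\sum_\chi|\nu^{\rm off}|^2\lesssim Q^{2\sigma+\mu(u)},\qquad\mu(u):=\max(1+1.125u,\ 0.4112+2.2664u).\tag{6.2}$$

### 6.2. Amplification

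Lemma 2.2 is strongest at size $Q^{3/2}$, which our end vectors do not reach. We reach it by traversing one block repeatedly, forward and backward.

Let $\alpha_j=P_j\cdots P_1\alpha_0$ be the left end after $j$ short blocks, and let $G_0^J\approx Q^{3/2}$. Let $\tilde\alpha_j=\cdots P_{j+1}P_{j+1}^*P_{j+1}\alpha_j$, with $J-j$ alternating factors. Put $\Theta(q,\chi)=\sum_{j<J}\nu(\tilde\alpha_j)$. Lemma 2.2 gives
$$\sum_{q\sim Q}\sum_\chi\Theta(q,\chi)\lesssim Q^{3-3\delta}.\tag{6.3}$$

The $P_j$ act as contractions on $\Pi_\chi\ell^2(V_q)$. Hölder's inequality for the spectral measure of $P_{j+1}^*P_{j+1}$ gives
$$\nu(\alpha_{j+1})\le\nu(\alpha_j)^{1-1/(J-j)}\,\Theta^{1/(J-j)}.$$
Iterating, for $j\le j'<J$,
$$\nu(\alpha_{j'})\le\nu(\alpha_j)^{1-\kappa}\Theta^\kappa,\qquad\kappa=\frac{j'-j}{J-j}.\tag{6.4}$$

### 6.3. Conclusion

Write $N=Q^\rho$, so that $1.6949\le\rho\le1.71$. By dyadic decomposition, it suffices to treat a set $\mathcal X$ of $Q^\mu$ pairs $(q,\chi)$ on which $c\asymp Q^{\tau-1}$ and $|S(q,\chi)|$ is constant up to a factor of two. After splitting into $\lesssim\mathfrak B$ parts, the hypotheses give
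$$-0.00885\le\tau\le\tau(\mu):=\min\Big(0.0089,\ \frac{1.5888-\mu}3,\ \frac{1.5888-\mu}2\Big).$$
In particular, $\mu\le1.6065$.

Flatness, contraction and (6.1) give $|S(q,\chi)|^2\lesssim N^{0.0208}/Q$. So if $\mu\le1.24$, the contribution of $\mathcal X$ is $\lesssim Q^{-0.76}N^{0.026}\le N^{-0.418}$.

Otherwise, choose $u\in[0.21,0.53]$ with $\mu(u)=\mu$. By (6.2), (6.3) and Markov's inequality, some pair in $\mathcal X$ has $\Theta\lesssim Q^{3-3\delta-\mu}$, and has $\nu^+\lesssim Q^\sigma$ for both end vectors of size $Q^{(1+u)/2}$.

Apply (6.1) with the right side of that size. Use (6.4) to extend the left side from that size to $NQ^{-(1+u)/2}$, so that $\kappa=2(\rho-1-u)/(2-u)$. The contribution of $\mathcal X$ is then $\lesssim N^{-0.4152}Q^\Psi$, where
$$\Psi=\mu+\tau(\mu)-2+2\sigma-\frac{2(\rho-1-u)}{2-u}(\sigma+\mu-0.8832)+0.4152\rho.$$

Since $\sigma+\mu-0.8832\ge1/2$, the function $\Psi$ decreases with $\rho$. So take $\rho=1.6949$. Wherever $\mu$ and $\tau(\mu)$ are linear in $u$, the function $\Psi$ is a linear function plus a positive multiple of $1/(2-u)$, and hence is convex. It is therefore enough to check the endpoints and break points:

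| $\mu$ | $u$ | $\tau(\mu)$ | upper bound for $\Psi$ |
|---|---|---|---|
| 1.24 | 0.21333 | 0.0089 | −0.0295 |
| 1.5621 | 0.49964 | 0.0089 | −0.0031 |
| 1.58034 | 0.51586 | 0.00282 | −0.0036 |
| 1.5888 | 0.51959 | 0 | −0.0019 |
| 1.6065 | 0.52740 | −0.00885 | −0.0009 |

This proves Theorem 6.1. ∎

## 7. Minor Arcs III: Average of $|S_N|^2$

**Theorem 7.1.** *For a word of either kind, there is a set $\mathcal Z$ of measure $\ll N^{-0.16}$ such that $\|S_N1_{\mathcal Z^c}\|^2\lesssim\mathfrak BN^{-0.00004}$.*

### 7.1. The Set $\mathcal Z$

Put $\Delta_1=N^{0.59}$. For each size $Y$ with $\Delta_0\le Y^2\le\Delta_1$, let $b(q)=\mathbf P(q\mid[y,y']\ne0)$. The divisor bound, Cauchy–Schwarz and (5.2) give
$$\sum_qb(q)\lesssim1,\qquad\sum_{q\sim Q}b(q)^2\lesssim\mathfrak B/Q.\tag{7.1}$$
Call $q\sim Q$ *discarded* if $Q<N^{0.5848}$, or $b(q)>c_+$, or $q$ is not flat. In each case (7.1) gives
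$$\frac QN\sum_{q\sim Q\text{ discarded}}b(q)\lesssim\mathfrak BN^{-0.4152}.$$

For each $Y$ and $Q$, apply (5.3) to $b$ restricted to the discarded moduli, with $\rho\approx Q/N$. Each of the $O(\log^2N)$ remainders has $\int r^2\lesssim\mathfrak B/N$. Let $\mathcal Z$ be the set where one of them, or $r_0$, exceeds $\mathfrak B^{1/2}N^{-0.4152}$. Its measure is $\lesssim N^{-0.1696}$. Off $\mathcal Z$, we have
$$D(\theta)\lesssim\mathfrak B\Delta_0^{-\delta},\qquad\sum_{q\text{ discarded}}b(q)1_{\|q\theta\|\lesssim q/N}\lesssim\mathfrak BN^{-0.4152}.\tag{7.2}$$

### 7.2. Completing the Sum

Put
$$\Phi=S_N1_{\mathcal Z^c},\qquad f(n)=N\int\Phi(\theta)e(-n\theta)\,d\theta,\qquad F_Y(x)=\mathbf E_yf([x,y]).$$
Then $\|\Phi\|^2=\mathbf E_xF_Y(x)$.

For $X=N/Y=T^i$, the vector $x$ has direction in $\bigcup_gg^{-1}I^-$, and $C^{-1}(cT)^i\le|x|\le CT^i$. Let $0\le\Upsilon_X\le1$ be a smooth function equal to $1$ on this region. Take it supported on directions in $I^-$, with the two length bounds relaxed by a factor of two. Its Fourier transform is $O(X^2)$, and is negligible beyond $N^{O(\varepsilon)}/X$. Lemma 2.1 gives $\sum_{g\in\mathcal G}\Upsilon_{X/T}(gx)\le\Upsilon_X(x)$.

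By Cauchy–Schwarz,
$$\|\Phi\|^4\ll V(Y):=X^{-2\delta}\sum_{x\in\mathbb Z^2}\Upsilon_X(x)|F_Y(x)|^2.$$
Poisson summation restricts the frequencies to $\|\theta y-\theta'y'\|\lesssim1/X$. Arguing as in Theorem 5.3, Schur's test and (7.2) give
$$V(\sqrt{\Delta_0})\lesssim\mathfrak BN^{2-2\delta}\Delta_0^{-1}\|\Phi\|^2.\tag{7.3}$$

Since $F_Y(x)=\mathbf E_gF_{Y/T}(g^{-1}x)$, separating the pairs with equal outermost letters gives
$$V(Y)\le T^{-2\delta}V(Y/T)+X^{2-2\delta}|\mathcal O(Y)|,\tag{7.4}$$
where
$$\mathcal O(Y)=X^{-2}\,\mathbf E_{y,y'}1_{\text{outermost letters differ}}\sum_x\Upsilon_X(x)f([x,y])\overline{f([x,y'])}.$$

### 7.3. The Off-Diagonal Terms

**Proposition 7.2.** *We have $|\mathcal O(Y)|\lesssim\mathfrak BN^{-0.4152}(1+\|\Phi\|^2)$.*

*Proof.* For these pairs, $|[y,y']|\approx Y^2$. The kernel of the map $(\theta,\theta')\mapsto\theta y-\theta'y'$ on $\mathbb T^2$ consists of the points $(\lambda a/q,a/q)$, where $q\mid[y,y']$, $(a,q)=1$ and $y'\equiv\lambda y\bmod q$.

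After Poisson summation, write $\theta=\lambda a/q+\beta$ and $\theta'=a/q+\beta'$. Then $|\beta|,|\beta'|\le N^{-1+O(\varepsilon)}$. Expanding in characters gives
$$|\mathcal O(Y)|\ll N^2\iint\sum_{q,\chi}c(q,\chi)\big(|\Phi_\beta(q,\chi)|^2+|\Phi_{\beta'}(q,\chi)|^2\big)\,d\beta\,d\beta'.$$
Here $c(q,\chi)=|\mathbf E\,\omega(y,y')1_{q\mid[y,y']}\chi(\lambda)|$. The weight $|\omega|\le1$ depends on $\beta,\beta'$, and is supported on pairs with different outermost letters.

Clearly $c\le b(q)$, so (7.2) disposes of the discarded moduli. For the others, fix a range $q\sim Q$. Writing $y=\gamma w$ and $y'=\gamma'w$, apply (2.3) to $\gamma^{-1}\gamma'w$. Parseval then gives
$$\sum_\chi c(q,\chi)^2\lesssim Q^{1-2\delta}b(q).\tag{7.5}$$
With (7.1), this verifies both moment hypotheses of Theorem 6.1. The spacing of Farey fractions also gives, for any $F$,
$$N\int_{|\beta|\lesssim1/N}\sum_{q\sim Q}\sum_\chi|F_\beta(q,\chi)|^2\,d\beta\lesssim\frac{Q^2}N\|F\|^2.\tag{7.6}$$
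So the terms with $c<c_-$ contribute $\lesssim N^{-0.4152}\|\Phi\|^2$.

In the remaining terms, write $\Phi=S_N-F'-F''$. Here $F'$ and $F''$ are the parts of $S_N1_{\mathcal Z}$ where $|S_N|<N^{-0.1}$ and $|S_N|\ge N^{-0.1}$, respectively. Theorem 6.1 handles $S_N$. By Corollary 5.4 and (7.6), the contribution of $F'$ is
$$\lesssim c_+\frac{Q^2}N\,\mathfrak BN^{-0.011}\ll\mathfrak BN^{-0.4158}.$$

For fixed $q$ and $\beta$, the function $F''$ is nonzero at only $Z\lesssim\mathfrak B^{1/3}N^{0.189}$ of the points $a/q+\beta$. Thus
$$\max_\chi|F''_\beta(q,\chi)|^2\le\frac Z{\varphi(q)}\sum_\chi|F''_\beta(q,\chi)|^2.$$
By Cauchy–Schwarz in $\chi$, (7.5), (7.6) and Corollary 5.4, its contribution is
$$\lesssim(Q^{1-2\delta}c_+)^{1/2}\Big(\frac ZQ\Big)^{1/2}\frac{Q^2}N\,\mathfrak B^{1/3}\lesssim\mathfrak BN^{-0.43}.\qquad∎$$

### 7.4. Conclusion

Iterating (7.4) from (7.3) up to $Y^2=\Delta_1$ gives
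$$\|\Phi\|^4\lesssim\mathfrak B(1+\|\Phi\|^2)\,N^{2-2\delta}\big(\Delta_0^{\delta-1}\Delta_1^{-\delta}+\Delta_1^{\delta-1}N^{-0.4152}\big).$$
The two exponents of $N$ are $-0.000111\ldots$ and $-0.000096$. Theorem 7.1 follows. ∎

## 8. Putting It All Together

### 8.1. The Minor Arcs

**Theorem 8.1.** *For a small absolute $\varepsilon$, there is an absolute $\eta>0$ with $\sum_n|\mathcal E_M(n)|^2\ll M^{-1-\eta}$.*

*Proof.* Apply Theorem 7.1, and Corollary 5.4 with $\lambda=1$, to words of the second kind. They give $\mathfrak B(N)\lesssim\mathfrak B(N^{0.6})$. On iterating, the exponents lost form a geometric series, so $\mathfrak B(N)\lesssim1$.

Fourier inversion gives $\hat R_M(\theta)=\sum_\ell\int\hat U(t)S_{T^\ell}(\theta+t/M)\,dt$, and the range $|t|>Q_0/4$ is negligible. If $\mathfrak M(\theta)\ne1$, the Dirichlet approximation to each remaining $\theta+t/M$ has $qK\gtrsim Q_0$. So Lemma 5.1 gives $|S_N|\lesssim Q_0^{-0.058}$ there.

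Use Theorem 7.1 off $\mathcal Z$, and Corollary 5.4 on $\mathcal Z$. By Parseval,
$$M\sum_n|\mathcal E_M(n)|^2\lesssim M^{-0.00004}+Q_0^{-0.006}.$$
Since $c_0$ is absolute, we can now fix $\varepsilon$. ∎

### 8.2. Conclusion

**Theorem 8.2.** *Theorems 4.1 and 8.1 imply Theorem 1.1.*

*Proof.* Return to arbitrary primitive $v,w$. The closure $\bar\Gamma$ in $\mathrm{SL}(2,\hat{\mathbb Z})$ is a group, being a closed subsemigroup of a compact group. By compactness, every admissible integer lies in $[v,\bar\Gamma w]$.

By Lemma 2.1, two suitable letters move any direction into the interior of $I^+$. Likewise, two inverse letters move any direction into the interior of $I^-$. Since $H$ is open, we may therefore write $\bar\Gamma$ as a finite union $\bigcup_i\gamma_iH\gamma_0$, where $\gamma_0,\gamma_i\in\Gamma$, and the vectors $v_i=\gamma_i^{-1}v$ and $w'=\gamma_0w$ satisfy the assumption of §2.1. Every admissible integer lies in some $[v_i,Hw']$, and all values $[v_i,Ww']$ belong to $\mathcal S$.

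In the semigroup case these values are positive. In the group case, either sign can be arranged, as follows. For distinct $g,g'\in\mathcal G$, the vectors $g^{-2}g'w'$ and $g^{-1}g'^{-1}gw'$ lie in opposite half-cones over $I^-$, because $[gw',g'w']$ is antisymmetric in $g,g'$. The matrix $g^2g'^{-1}$ carries them to opposite half-cones over $I^+$. Either image may replace $w'$ without changing $Hw'$. So it suffices to treat positive $n$.

If $n\in[M,2M]$ is admissible but not in $\mathcal S$, then for some $i$ we have $n\in[v_i,Hw']$ and $R_M(n)=0$. Theorem 4.1 then gives $|\mathcal E_M(n)|\gg(M\log\log M)^{-1}$. By Theorem 8.1, there are $\ll M^{1-\eta}(\log\log M)^2$ such integers. Summing over dyadic $M$ completes the proof. ∎
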